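\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\edge}{edge}

\begin{document}

\title{Convolution powers and the spectral edges of random compressions}
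\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use free convolution powers with a completely positive exponent to
locate the extreme eigenvalues of random submatrices of deterministic
matrices. For a unit-norm tight frame of $N$ vectors with coherence
$o(1/\log N)$, the nontrivial eigenvalues of a random subframe stay near
the support of the MANOVA law, and this order of coherence is optimal. We
prove the convergence of the spectral edges conjectured by Haikin, Zamir and
Gavish for equiangular tight frames, and by Tropp for the discrete Fourier
transform.

We also prove strong asymptotic freeness for fast transforms. If $H$ is a
normalized Hadamard matrix and the $D_i$ are independent diagonal sign
matrices, then conjugation by $D_0HD_1HD_2HD_3$ makes arbitrary strongly
convergent deterministic families strongly asymptotically free, as
conjugation by a Haar unitary does. Two Hadamard factors do not suffice.
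\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random submatrices and convolution powers}

Free probability describes what happens to a matrix when it is compressed to
a subspace in general position. Nica and Speicher \cite{NS} showed that
compression by a free projection of trace $p$ is, up to a dilation, the free
convolution power with exponent $1/p$. If the matrix is a projection of
normalized trace $\gamma$, the result is the MANOVA law. Apart from possible
atoms at $0$ and $1$, it is supported on the interval with endpoints
\begin{equation}\label{eq:edges}
\lambda_\pm(p,\gamma)=\bigl(\sqrt{p(1-\gamma)}\pm\sqrt{\gamma(1-p)}\bigr)^2 .
\end{equation}
For a Haar distributed subspace, the extreme nontrivial eigenvalues converge
to these endpoints \cite{Col}.

In signal processing much less is random. The projection is a fixed
structured matrix, and the subspace is spanned by a random set of
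coordinates. Experiments indicated that the answer is nevertheless the same.
Tropp \cite{Tro} conjectured that the expected norm of a random
$\delta N\times\delta N$ submatrix of the unitary Fourier matrix tends to
$2\sqrt{\delta(1-\delta)}$ for $\delta\le 1/2$. Haikin, Zamir and Gavish
\cite{HZG} conjectured that random subsets of equiangular tight frames, and
of several other deterministic frames, follow the MANOVA law, including its
extreme eigenvalues.

The limiting eigenvalue \emph{distribution} has been identified by Farrell
\cite{Far} for the Fourier matrix, by Magsino, Mixon and Parshall \cite{MMP}
for Paley frames, and by Kunisky \cite{Kun} for general classes of tight
frames. Such theorems do not exclude outliers. For the upper edge, Kunisky
gave a sufficient condition in a special range of parameters, and verified it
for unitarily invariant projections. The norm bounds in \cite{Tro,CD} lose
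constant factors. The sharp inequalities of \cite{BBvH,BvH} compare a sum of
small independent matrices with a semicircular model, whereas here the
summands are not small and the limit is not semicircular.

We settle the edge problem. Let $P$ be an $N\times N$ projection with constant
diagonal $\gamma$, let
$\epsilon=\max_{i\ne j}|P_{ij}|/\min(\gamma,1-\gamma)$, and let $P_S$ be the
principal submatrix in which each index is kept independently with
probability $p$. Theorem \ref{thm:frames} states that
\begin{equation}\label{eq:intro}
\bP\bigl(P_S\text{ has an eigenvalue in }
(0,1)\setminus[\lambda_--u,\lambda_++u]\bigr)\le 2N e^{-u^2/(20\epsilon)} .
\end{equation}
Thus there are no outliers when $\epsilon\log N\to0$. Example \ref{ex:comb}
shows that boundedness of $\epsilon\log N$ is not enough. The inequality is a
case of Theorem \ref{thm:sub}, which treats an arbitrary Hermitian matrix
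sampled with unequal probabilities. The two conjectured limits are obtained
in Corollary \ref{cor:conj}. We do not address the exact inequality at finite
$N$ that Tropp also proposed, or the rates of convergence suggested in
\cite{HZG}.

\subsection{Relations with strong convergence}

A tuple of matrices converges \emph{strongly} if both the normalized trace and
the operator norm of every polynomial converge. Haagerup and Thorbj{\o}rnsen
\cite{HT} proved strong convergence for GUE matrices, and Bordenave and
Collins \cite{BC} for random permutations. Collins and Male \cite{CM} proved
that two strongly convergent families become strongly asymptotically free
when one of them is conjugated by a Haar unitary.

For traces alone, the Haar unitary can be replaced by a Hadamard matrix
randomized with signed permutations. This is due to Anderson and Farrell
\cite{AF}, following \cite{TCSV}. In algorithms, a Haar rotation is commonly
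replaced by a product of Hadamard matrices and random diagonal sign matrices,
which can be applied in time $O(N\log N)$ \cite{AC}. Three such rounds were
found in \cite{AILRS} to behave experimentally like a true rotation, while
two were not.

We show in Theorem \ref{thm:fast} that the theorem of Collins and Male holds
with the Haar unitary replaced by either of
\begin{equation}\label{eq:fast}
U=D_0HD_1HD_2HD_3,\qquad U=W_1HW_2 .
\end{equation}
Here $H$ is any unitary matrix whose entries have modulus $N^{-1/2}$, the
$D_i$ are independent diagonal sign matrices, and the $W_i$ are independent
signed permutation matrices. No incoherence is assumed of the two families.
The first form fails with two Hadamard factors (Example \ref{ex:two}). We know
of no earlier proof of these statements, or of the two conjectures above.

\subsection{The role of completely positive exponents}

Anshelevich, Belinschi, F\'evrier and Nica \cite{ABFN} showed that, over an
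algebra $\cB$, the exponent of a free convolution power may be any linear map
$\eta:\cB\to\cB$ for which $\eta-1$ is completely positive. The power is then
governed by a fixed point equation which involves only $\eta$ and the Boolean
transform of the original distribution. See also \cite{CJ}.

Both of our problems are powers of this kind. Keeping the $j$-th coordinate
with probability $p_j$ corresponds to multiplication by $\diag(1/p_j)$. Adding
two free matrix-valued variables corresponds to the map
$(b_1,b_2)\mapsto(b_1+b_2,b_1+b_2)$. To the right of the spectrum, the fixed
point is a selfadjoint element $\omega$.

The new step is to show that $\omega$ also certifies an upper bound for the
random matrix. We let the matrix act on vector-valued polynomials of low
degree in the independent variables. On such polynomials, an incoherent matrix
is nearly dominated by an operator which treats each coordinate separately and
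is built from the Boolean transform at $\omega$ (Lemma \ref{lem:boolean}). What
remains is a computation in one variable, and it reproduces the fixed point
equation.

Several ingredients have precedents. Variational certificates for the norms of
free operators are due to Lehner \cite{Leh}. Closest to our method is
\cite{BKNPW}, where bounds of Lehner type are proved for operators with
deformed commutation relations by restricting to boundedly many particles.
Letting a disordered matrix act on functions of the disorder is the augmented
space method of \cite{Moo}. Our incoherence condition resembles the one used
for semirandom matrices in \cite{DLS}.

\subsection{Organization of the paper}

Section 2 collects what we need about convolution powers, strong convergence
and functions of independent variables. Section 3 proves the general bound for
random principal submatrices, and Section 4 applies it to frames and unitary
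matrices. Section 5 proves strong asymptotic freeness when one family is
incoherent. Section 6 removes this assumption for the transforms
(\ref{eq:fast}) and derives the conjectured limits. Section 7 contains
examples.

\section{Preliminaries}

We write $x>0$ when $x$ is positive and invertible, and $\lmax(x)$ for the
maximum of the spectrum of a selfadjoint $x$. The normalized trace on $M_N$ is
$\tr$.

\subsection{Convolution powers}

Let $\cM$ be a unital $C^*$-algebra with a faithful tracial state $\tau$. Let
$\cB$ be a finite-dimensional unital $C^*$-subalgebra, and let
$\Phi:\cM\to\cB$ be the $\tau$-preserving conditional expectation. For a
selfadjoint $X\in\cM$ with $\cB$-valued distribution $\mu$, and for $b\in\cB$
with $\Im b>0$, put
\[
G_\mu(b)=\Phi[(b-X)^{-1}],\qquad h_\mu(b)=G_\mu(b)^{-1}-b .
\]
Up to a sign and the substitution $b\mapsto b^{-1}$, the function $h_\mu$ is
the Boolean transform of $\mu$. If $e$ is the projection of $L^2(\cM)$ onto
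$\cB$, the Schur complement formula gives, on the range of $e$,
\[
-h_\mu(b)=eXe+eXe^\perp(b-e^\perp Xe^\perp)^{-1}e^\perp Xe .
\]
Hence $\Im h_\mu\ge0$, and $h_\mu$ is bounded on $\{\Im b\ge1\}$.

We use the following results of \cite[Theorems 7.9 and 8.4]{ABFN}. Suppose that
$\eta-1$ is completely positive. Then $R_\nu=\eta\circ R_\mu$ defines the
distribution $\nu=\mu^{\boxplus\eta}$ of a bounded selfadjoint element.
Moreover, there is an analytic self-map $\omega(\cdot)$ of
$\{b\in\cB:\Im b>0\}$ with
\begin{equation}\label{eq:subord}
G_\nu(b)=G_\mu(\omega(b)),\qquad \omega(b)=b+(\eta-1)h_\mu(\omega(b)).
\end{equation}

\begin{notation}
The function $z\mapsto\tau(G_\nu(z))$, for scalar $z$, is the Cauchy transform
of a compactly supported probability measure. We denote the maximum of its
support by $\edge(\nu)$.
\end{notation}

\begin{proposition}\label{prop:real}
For every $y>\edge(\mu^{\boxplus\eta})$ there is a selfadjoint $\omega\in\cB$
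such that $\omega-X>0$ and, with $g=\Phi[(\omega-X)^{-1}]$,
\begin{equation}\label{eq:real}
y=g^{-1}+\eta(\omega-g^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
For scalar $z$ with $\Im z>0$ let $K(z)=(\omega(z)-X)^{-1}$. By
(\ref{eq:subord}) we have $\Im\omega(z)\ge\Im z$, and $\omega(z)=z+O(1)$ for
$\Im z\ge1$. So for $v\in\cM$ with $\tau(v^*v)=1$, the function
$\tau(v^*K(z)v)$ is the Cauchy transform of a probability measure $\sigma_v$.
Since $\Im K(z)\le0$,
\[
-\Im\tau(v^*K(z)v)\le-\|v\|^2\,\Im\tau(K(z))=-\|v\|^2\,\Im\tau(G_\nu(z)).
\]
By Stieltjes inversion, all the $\sigma_v$ are supported in one interval
$[c,\edge(\nu)]$. Their Cauchy transforms are therefore Lipschitz near $y$,
uniformly in $v$. The norm on $L^2(\cM)$ is at most twice the numerical radius,
so $K(z)$ converges in norm as $z\to y$. The limit is selfadjoint and at least
$(y-c)^{-1}$. Thus $\omega(z)=X+K(z)^{-1}$ converges to a selfadjoint
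$\omega\in\cB$ with $\omega-X>0$. Passing to the limit in (\ref{eq:subord})
gives (\ref{eq:real}).
\end{proof}

We will use two exponents. The first describes sampling.

\begin{corollary}\label{cor:sampling}
Let $T\in M_N$ be Hermitian, let $p_1,\dots,p_N\in(0,1]$, and put
$\Delta=\diag(p_j)$. Let $\mu$ be the distribution of $\Delta^{1/2}T\Delta^{1/2}$
over the diagonal matrices, and let $\eta(b)=\Delta^{-1}b$. For every
$y>\edge(\mu^{\boxplus\eta})$ there is a real diagonal $\omega$ with
$\omega-T>0$ such that the numbers $g_j=((\omega-T)^{-1})_{jj}$ satisfy
\[
y=\omega_j-\frac{1-p_j}{g_j},\qquad 1\le j\le N .
\]
\end{corollary}

\begin{proof}
The map $\eta-1$ is completely positive because $p_j\le1$. Let
$\tilde\omega,\tilde g$ be given by Proposition \ref{prop:real}, and put
$\omega=\Delta^{-1}\tilde\omega$. Then $g_j=p_j\tilde g_j$, and (\ref{eq:real})
reads $y=p_j/g_j+\omega_j-1/g_j$.
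\end{proof}

The second exponent recovers the subordination equations of a free sum. Let
$\cA_1,\cA_2$ be unital $C^*$-algebras with faithful tracial states, and let
$\cA_1*\cA_2$ be their reduced free product. All these traces are denoted by
$\tau$.

\begin{corollary}\label{cor:sum}
Let $x_i\in M_n(\cA_i)$ be selfadjoint, and let $y>\lmax(x_1+x_2)$, computed in
$M_n(\cA_1*\cA_2)$. There are selfadjoint $\omega_1,\omega_2,g\in M_n$ with
\[
\omega_i-x_i>0,\qquad(\mathrm{id}\otimes\tau)[(\omega_i-x_i)^{-1}]=g,\qquad
y=\omega_1+\omega_2-g^{-1}.
\]
\end{corollary}

\begin{proof}
Take $X=x_1\oplus x_2$, $\cB=M_n\oplus M_n$ and
$\eta(b_1,b_2)=(b_1+b_2,b_1+b_2)$. Then $\eta-1$ exchanges the summands, so it
is completely positive. As $x_1,x_2$ are free over $M_n$,
\[
R_\nu(b,b)=\eta\bigl(R_{x_1}(b),R_{x_2}(b)\bigr)
=\bigl(R_{x_1+x_2}(b),R_{x_1+x_2}(b)\bigr).
\]
For large $z$, the Cauchy transform $G=G_\nu(z)$ is the unique small solution
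of $zG=1+R_\nu(G)G$. Both of its components therefore equal $G_{x_1+x_2}(z)$,
and $\edge(\nu)=\lmax(x_1+x_2)$. Now apply Proposition \ref{prop:real}. The two
components of (\ref{eq:real}) show that the two components of $g$ agree, and
give the last identity.
\end{proof}

\subsection{Strong convergence}

A tuple $A^N$ of $N\times N$ matrices \emph{converges strongly} to a tuple $a$
generating $\cA_1$ if $\tr P(A^N)\to\tau(P(a))$ and $\|P(A^N)\|\to\|P(a)\|$ for
every $*$-polynomial $P$. The index $N$ may run through a subsequence. The same
limits then hold for polynomials with matrix coefficients, and the spectra of
selfadjoint polynomials converge in Hausdorff distance \cite{CM}. Since $\tau$
is faithful, convergence of traces already implies
$\liminf\|P(A^N)\|\ge\|P(a)\|$.

The next lemma is a form of Pisier's linearization argument \cite{Pis}.

\begin{lemma}\label{lem:lin}
Let $A^N\to a$ and $B^N\to b$ strongly, where $a,b$ generate $\cA_1,\cA_2$.
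Suppose that
\begin{equation}\label{eq:lin}
\limsup_N\lmax\bigl(P_1(A^N)+P_2(B^N)\bigr)\le\lmax\bigl(P_1(a)+P_2(b)\bigr)
\end{equation}
for all selfadjoint polynomials $P_1,P_2$ with matrix coefficients, where $a,b$
are regarded in $\cA_1*\cA_2$. Then $\limsup\|P(A^N,B^N)\|\le\|P(a,b)\|$ for
every $*$-polynomial $P$.
\end{lemma}

\begin{proof}
The two sequences define unital $*$-homomorphisms $\pi_i$ from $\cA_i$ to
$\prod M_N/\bigoplus M_N$. Represent the latter algebra faithfully on a Hilbert
space. By (\ref{eq:lin}) and density, $x_1+x_2\le0$ implies
$\pi_1(x_1)+\pi_2(x_2)\le0$ for selfadjoint $x_i\in M_n(\cA_i)$. So
$x_1+x_2\mapsto\pi_1(x_1)+\pi_2(x_2)$ is a well defined unital completely
positive map on $\cA_1+\cA_2$. By Arveson's theorem it has a completely
positive extension to $\cA_1*\cA_2$. The multiplicative domain of the extension
contains $\cA_1$ and $\cA_2$. The extension is therefore a $*$-homomorphism,
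and it is contractive.
\end{proof}

\subsection{Functions of independent variables}

Let $\xi_1,\dots,\xi_m$ be independent random variables, each with finitely
many values, and let $\bE_j$ denote integration over $\xi_j$. A function
$F(\xi_1,\dots,\xi_m)$ with values in $\bC^M$ has the orthogonal decomposition
\[
F=\sum_{J\subseteq\{1,\dots,m\}}F^J,\qquad
F^J=\prod_{j\in J}(1-\bE_j)\prod_{j\notin J}\bE_j\,F .
\]
Inner products and norms of such functions are taken in $L^2$. Let $\cH_r$ be
the space of those $F$ for which $F^J=0$ whenever $|J|>r$. Deterministic
matrices commute with the maps $F\mapsto F^J$. Multiplication by a function of
a single $\xi_j$ maps $\cH_r$ into $\cH_{r+1}$. The same is then true of a block
diagonal matrix in which each block depends on a single variable.

\begin{lemma}\label{lem:moment}
Let $Y=Y(\xi_1,\dots,\xi_m)\in M_M$ be positive semidefinite, with
$Y\cH_r\subseteq\cH_{r+2}$ for all $r$. Suppose that
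$\ip{F}{YF}\le\Lambda\|F\|^2$ for all $F\in\cH_{2q}$. Then for $t>0$,
\[
\bP(\|Y\|>\Lambda+t)\le M\Bigl(\frac{\Lambda}{\Lambda+t}\Bigr)^{2q}.
\]
\end{lemma}

\begin{proof}
The compression $Y'$ of $Y$ to $\cH_{2q}$ satisfies $0\le Y'\le\Lambda$. For a
constant unit vector $v$, all of $v,Yv,\dots,Y^qv$ lie in $\cH_{2q}$. Hence
$\|Y^qv\|=\|(Y')^qv\|\le\Lambda^q$. Summing over an orthonormal basis gives
$\bE\Tr Y^{2q}\le M\Lambda^{2q}$, and Markov's inequality applies.
\end{proof}

\section{Random principal submatrices}

\begin{notation}
Throughout this section, $T\in M_N$ is a nonzero Hermitian matrix and $\omega$
is a real diagonal matrix with $\omega-T>0$. We put $G=(\omega-T)^{-1}$ and
denote its diagonal part by $g=\diag(g_j)$. A subscript $J$ denotes the
principal submatrix indexed by $J$. Let $\theta(r)$ be the least $\theta\ge0$
such that
\[
G_J\le(1+\theta)g_J\quad\text{whenever }|J|\le r .
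\]
Estimating row sums gives
\begin{equation}\label{eq:gersh}
\theta(r)\le(r-1)\max_{i\ne j}\frac{|G_{ij}|}{\sqrt{g_ig_j}} .
\end{equation}
\end{notation}

We will repeatedly use the inequality
\begin{equation}\label{eq:var}
\ip{v}{C^{-1}v}\ge2\Re\ip{v}{w}-\ip{w}{Cw},\qquad C>0,
\end{equation}
which follows by expanding $\|C^{-1/2}v-C^{1/2}w\|^2$.

\begin{lemma}\label{lem:boolean}
Let $\xi_1,\dots,\xi_N$ be independent. For $F=(F_1,\dots,F_N)\in\cH_r$,
\[
\ip{F}{(\omega-T)F}\ge\frac1{1+\theta(r)}\sum_{j=1}^N\frac{\|F_j-\bE_jF_j\|^2}{g_j}.
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta(r)$. Let $|J|\le r$ and $v\in\bC^N$. Apply (\ref{eq:var})
with $C=G$, with $w_j=v_j/((1+\theta)g_j)$ for $j\in J$, and with $w_j=0$
otherwise. This gives
\[
\ip{v}{(\omega-T)v}\ge\frac1{1+\theta}\sum_{j\in J}\frac{|v_j|^2}{g_j}.
\]
Take $v=F^J$, integrate, and sum over $J$. The left-hand sides add up to
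$\ip{F}{(\omega-T)F}$, because $\omega-T$ is deterministic. On the right,
$\sum_{J\ni j}\|F_j^J\|^2=\|F_j-\bE_jF_j\|^2$.
\end{proof}

\begin{remark}
If $\theta(r)$ is neglected, the lemma says that on $\cH_r$
\[
T\le\bigoplus_j\bigl(\omega_j-g_j^{-1}+g_j^{-1}\bE_j\bigr).
\]
The diagonal matrix $\omega-g^{-1}$ is $-h_\mu(\omega)$, for the distribution
$\mu$ of $T$ over the diagonal. This is the domination described in the
introduction.
\end{remark}

\begin{theorem}\label{thm:sub}
Let $S\subseteq\{1,\dots,N\}$ contain each $j$ independently with probability
$p_j\in(0,1]$, and put
\[
y=\max_j\Bigl(\omega_j-\frac{1-p_j}{g_j}\Bigr).
\]
Then for every integer $q\ge1$ and every $t>0$,
\[
\bP\Bigl(\lmax(T_S)>y+\theta(2q+1)\|g^{-1}\|+t\Bigr)
\le N\Bigl(1+\frac{t}{2\|T\|}\Bigr)^{-2q},
\]
where $\lmax(T_\emptyset)=-\infty$. Every number larger than the edge of the
convolution power in Corollary \ref{cor:sampling} is of the form $y$ for some
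$\omega$.
\end{theorem}

\begin{proof}
The last assertion is Corollary \ref{cor:sampling}. Let $\xi_j$ be the indicator
of $j\in S$, let $Q=\diag(\xi_j)$, and write $\theta=\theta(2q+1)$. Given
$F\in\cH_{2q}$, put $F'=QF\in\cH_{2q+1}$. The coordinate $F_j'$ is $\xi_j$
times a function which does not depend on $\xi_j$. Therefore
\[
\|F'_j-\bE_jF'_j\|^2=(1-p_j)\|F'_j\|^2 .
\]
By Lemma \ref{lem:boolean},
\[
\ip{F'}{TF'}\le\sum_j\Bigl(\omega_j-\frac{1-p_j}{(1+\theta)g_j}\Bigr)\|F'_j\|^2
\le\bigl(y+\theta\|g^{-1}\|\bigr)\|F'\|^2 .
\]
Put $Y=Q(T+\|T\|)Q\ge0$ and $\Lambda=y+\theta\|g^{-1}\|+\|T\|$. The last
inequality shows that $\Lambda\ge0$, and that $\ip{F}{YF}\le\Lambda\|F\|^2$ on
$\cH_{2q}$. The event in the theorem is $\{\|Y\|>\Lambda+t\}$. It is empty if
$\Lambda\ge2\|T\|$. Otherwise Lemma \ref{lem:moment} gives the bound.
\end{proof}

\section{Tight frames and unitary matrices}

The Gram matrix of a unit-norm tight frame of $N$ vectors in dimension
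$\gamma N$ is $P/\gamma$, where $P$ is a projection with constant diagonal
$\gamma$. The coherence of the frame is $\max_{i\ne j}|P_{ij}|/\gamma$.

\begin{theorem}\label{thm:frames}
Let $P\in M_N$ be a projection with constant diagonal $\gamma\in(0,1)$, and put
$\epsilon=\max_{i\ne j}|P_{ij}|/\min(\gamma,1-\gamma)$. Let $S$ contain each
index independently with probability $p\in(0,1)$, and let
$\lambda_\pm=\lambda_\pm(p,\gamma)$.

$1^o$ If $p+\gamma<1$, then for all $u>0$,
\[
\bP\bigl(\lmax(P_S)>\lambda_++u\bigr)\le Ne^{-u^2/(20\epsilon)} .
\]

$2^o$ For all $p$, $\gamma$ and $u>0$, inequality (\ref{eq:intro}) holds.
\end{theorem}

\begin{proof}
$1^o$ Put $s=\sqrt{(1-p)\gamma(1-\gamma)/p}$. Since $p+\gamma<1$ we have
$s>\gamma$, so the scalar $\omega=s+1-\gamma$ exceeds $1$. With $T=P$,
\[
G=\frac1\omega+\frac{P}{\omega(\omega-1)},\qquad
g^{-1}=\frac{\omega(\omega-1)}{s}=s+1-2\gamma-\frac{\gamma(1-\gamma)}s .
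\]
Consequently
\[
y=\omega-\frac{1-p}{g}
=p+\gamma-2p\gamma+ps+\frac{(1-p)\gamma(1-\gamma)}{s}=\lambda_+ .
\]
For $i\ne j$ we have $|G_{ij}|/g=|P_{ij}|/s\le\gamma\epsilon/s$. Also
$g^{-1}\le\omega$ and $\gamma\omega/s\le1$. Hence (\ref{eq:gersh}) gives
$\theta(2q+1)\,g^{-1}\le2q\epsilon$.

We may assume that $u\le1$. If $u<4\epsilon$, the asserted bound exceeds $1$,
since $N\ge2$. Otherwise take $t=u/2$ and
$q=\lfloor u/(4\epsilon)\rfloor\ge u/(8\epsilon)$ in Theorem \ref{thm:sub}. As
$\log(1+u/4)\ge u/5$, the result follows.

$2^o$ Write $P=\left(\begin{smallmatrix}P_S&C\\C^*&P_{S^c}\end{smallmatrix}\right)$.
If $P_Sv=\lambda v$ with $0<\lambda<1$ and $v\ne0$, then $P^2=P$ gives
$C^*v\ne0$ and $(1-P_{S^c})C^*v=\lambda C^*v$. So every eigenvalue of $P_S$ in
$(0,1)$ is an eigenvalue of $(1-P)_{S^c}$.

We can now bound these eigenvalues from above. If $p+\gamma<1$, use $1^o$. If
$p+\gamma>1$, apply $1^o$ to $1-P$ and $S^c$, noting that
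$\lambda_+(1-p,1-\gamma)=\lambda_+(p,\gamma)$. If $p+\gamma=1$, then
$\lambda_+=1$. For the bound from below, apply the upper bound to
$(1-P)_S=1-P_S$ and use $\lambda_+(p,1-\gamma)=1-\lambda_-(p,\gamma)$.
\end{proof}

For an equiangular tight frame, $|P_{ij}|^2=\gamma(1-\gamma)/(N-1)$. When
$\gamma$ stays away from $0$ and $1$, the nontrivial eigenvalues thus lie within
$O(N^{-1/4}\sqrt{\log N})$ of $[\lambda_-,\lambda_+]$ with high probability.

In the next result the exponent is $(1/\alpha,1/\beta)$, which is not a scalar
unless $\alpha=\beta$.

\begin{theorem}\label{thm:unitary}
Let $U\in M_N$ be unitary, with $|U_{ij}|\le\epsilon$ for all $i,j$. Keep each
row with probability $\alpha>0$ and each column with probability $\beta>0$, all
independently, and let $U'$ be the resulting submatrix. Suppose that
$\alpha+\beta<1$, and put $w=\sqrt{(1-\alpha)(1-\beta)/(\alpha\beta)}$. Then for
all $u>0$,
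\[
\bP\Bigl(\|U'\|>\sqrt{\lambda_+(\alpha,\beta)}+u\Bigr)
\le2N\exp\Bigl(-\frac{u^2}{20\,\epsilon\sqrt w}\Bigr).
\]
\end{theorem}

\begin{proof}
Note that $w>1$. Put $y=\sqrt{\lambda_+(\alpha,\beta)}\le1$ and
\[
\omega_1=\frac{\beta w+1-\beta}{y},\qquad\omega_2=\frac{\alpha w+1-\alpha}{y}.
\]
Then $\omega_1,\omega_2\ge1$, and multiplying out gives $\omega_1\omega_2=w$.
Take $\omega=\omega_1I_N\oplus\omega_2I_N$ and
\[
T=\begin{pmatrix}0&U\\U^*&0\end{pmatrix},\qquad\text{so that}\qquad
G=\frac1{w-1}\begin{pmatrix}\omega_2&U\\U^*&\omega_1\end{pmatrix}>0 .
\]
For a row index, $\omega_1-(1-\alpha)(w-1)/\omega_2=y$, and the same value is
obtained for a column index. Moreover $\|g^{-1}\|\le w$, and (\ref{eq:gersh})
gives $\theta(2q+1)\le2q\epsilon/\sqrt w$. If $U'$ is not empty, its norm is the
largest eigenvalue of the corresponding principal submatrix of $T$. We conclude
as in Theorem \ref{thm:frames}, with $\epsilon\sqrt w$ in place of $\epsilon$.
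\end{proof}

\section{Strong asymptotic freeness with one incoherent family}

We now replace the random projection by a random conjugate of an arbitrary
family. Random matrices with different $N$ are taken to be independent.

\begin{notation}
We view $C\in M_n\otimes M_N$ as an $N\times N$ matrix with entries in $M_n$, and
put $\|C\|_{(s)}=\max_{|J|\le s}\|C_J\|$. Given a partition $I_1,\dots,I_m$ of
$\{1,\dots,N\}$, the corresponding blocks of $C$ are denoted by $C[i,j]$. The
average of the diagonal entries of $C$ over $I_j$ is denoted by
$\overline C_j\in M_n$.

In this section $W=W_1\oplus\dots\oplus W_m$, where the $W_j$ are independent and
$W_j$ is a uniformly random signed permutation matrix on $\bC^{I_j}$. The $W_j$
play the role of the variables $\xi_j$, and $F_j$ is the $j$-th block of a
function $F$ with values in $\bC^n\otimes\bC^N$. We have
\begin{equation}\label{eq:W}
\bE W_j=0,\qquad\bE\bigl(W_j^*\,C[j,j]\,W_j\bigr)=\overline C_j\otimes1 .
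\end{equation}
If all the blocks are singletons, $W$ is a diagonal matrix of independent signs.
\end{notation}

\begin{definition}
$1^o$ A tuple $B^N$ converging strongly to $b$ is \emph{incoherent} if
$\|P(B^N)-\tau(P(b))\|_{(\log^7N)}\to0$ for every $*$-polynomial $P$.

$2^o$ A tuple $A^N$ converging strongly to $a$ is \emph{balanced}, for a given
sequence of partitions, if
$\max_j\bigl|\overline{P(A^N)}_j-\tau(P(a))\bigr|\to0$ for every $*$-polynomial
$P$.
\end{definition}

Both properties pass to matrix coefficients. By uniform polynomial
approximation, they also pass to inverses of selfadjoint polynomials whose limit
is positive and invertible.

The next lemma splits the functions of low degree into two parts. On one part
$W^*CW$ looks like a constant. On the other, so does every incoherent matrix.

\begin{lemma}\label{lem:split}
Suppose that all blocks have size at most $k$. Let $\mathcal C$ be a set of
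$\ell$ matrices in $M_n\otimes M_N$ of norm at most $K$. Let $r\ge1$ and
$\theta>0$, and put
\[
s=kr\Bigl(1+\frac{2\ell nkK^2(r+1)^2}{\theta^2}\Bigr).
\]
There is an orthogonal projection $\Pi$ on the space of functions with values in
$\bC^n\otimes\bC^N$ which commutes with $M_n$, preserves every $\cH_{r'}$,
vanishes on constants, and has the following properties for $F,F'\in\cH_r$.

$1^o$ If $\Pi F=\Pi F'=0$, then for $C\in\mathcal C$ and $c\in M_n$,
\[
|\ip{F'}{(W^*CW-c)F}|\le\bigl(\theta+\max_j\|\overline C_j-c\|\bigr)\|F\|\,\|F'\| .
\]

$2^o$ If $\Pi F=F$ and $\Pi F'=F'$, then
$|\ip{F'}{ZF}|\le\|Z\|_{(s)}\|F\|\,\|F'\|$ for every deterministic matrix $Z$.
\end{lemma}

\begin{proof}
Call $i\ne j$ \emph{adjacent} if, for some $C\in\mathcal C$, one of $C[i,j]$ and
$C[j,i]$ has norm larger than $\theta/(r+1)$. For fixed $i$,
\[
\sum_j\|C[i,j]\|^2\le\Tr\,(CC^*)[i,i]\le nkK^2,
\]
and likewise for columns. So each $i$ has at most
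$2\ell nkK^2(r+1)^2/\theta^2$ neighbours. Let $\widehat J$ consist of $J$ and its
neighbours. Define $\Pi$ by letting $(\Pi F)^J$ be the coordinate projection of
$F^J$ onto the blocks indexed by $\widehat J$. This projection commutes with
$M_n$, preserves every $\cH_{r'}$ and vanishes on constants.

If $|J|\le r$, the blocks indexed by $\widehat J$ contain at most $s$ indices.
Since $\ip{F'}{ZF}=\sum_J\ip{F'^J}{ZF^J}$, statement $2^o$ follows from the
Cauchy--Schwarz inequality.

For $1^o$, observe that $\Pi F=0$ means that each $F_j$ depends neither on $W_j$
nor on the $W_i$ with $i$ adjacent to $j$. We split
$\sum_{i,j}\ip{W_iF'_i}{C[i,j]W_jF_j}$ into three parts. By (\ref{eq:W}), the
terms with $i=j$ add up to $\sum_j\ip{F_j'}{\overline C_jF_j}$. A term with $i$
adjacent to $j$ vanishes on integrating over $W_i$, since neither $F_i'$ nor
$W_jF_j$ depends on $W_i$.

The remaining terms add up to $\ip{WF'}{\widetilde CWF}$, where $\widetilde C$ is
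deterministic and all its blocks have norm at most $\theta/(r+1)$. Now
$WF\in\cH_{r+1}$ and $\bE_j(W_jF_j)=0$. Hence $(WF)^J$ is supported on the blocks
indexed by $J$, and there are at most $r+1$ of them. The same holds for $F'$.
The compression of $\widetilde C$ to these blocks has norm at most $\theta$, so
this part is at most $\theta\|F\|\,\|F'\|$ in modulus.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A^N$ and $B^N$ be deterministic tuples converging strongly to $a$ and $b$.
Suppose that $B^N$ is incoherent, and that $A^N$ is balanced for partitions
whose blocks have size at most $k=O(\log^{3/2}N)$. Then, almost surely,
$(W^*A^NW,B^N)$ converges strongly to $(a,b)$ in the reduced free product.
\end{theorem}

\begin{proof}
\emph{Traces.} Let $P_1,\dots,P_\ell$ be polynomials with $\tau(P_i(a))=0$, and
let $Q_1,\dots,Q_{\ell-1}$ be polynomials with $\tau(Q_i(b))=0$. Put
$X_i=W^*P_i(A^N)W$ and $Z_i=Q_i(B^N)$. Fix $\theta\in(0,1)$, and apply Lemma
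\ref{lem:split} with $n=1$, $r=2\ell$ and $\mathcal C=\{P_i(A^N)\}$. Here
$s=O(\log^3N)$. For large $N$ we obtain
\begin{align*}
\|(1-\Pi)X_iF\|&\le2\theta\|F\|&&\text{if }F\in\cH_{r-2}\text{ and }\Pi F=0,\\
\|\Pi Z_iF\|&\le2\theta\|F\|&&\text{if }F\in\cH_{r}\text{ and }\Pi F=F .
\end{align*}
A constant unit vector $v$ lies in the kernel of $\Pi$. Applying the two
estimates alternately, we see that $X_1Z_1\cdots Z_{\ell-1}X_\ell v$ is within
$O(\theta)$ of the range of $\Pi$, which is orthogonal to the constants. Since
$\theta$ is arbitrary,
\[
\|\bE(X_1Z_1\cdots Z_{\ell-1}X_\ell)\|\to0 .
\]
This remains true after multiplication on either side by a polynomial in $B^N$.
Thus the expected trace of every alternating product of centered polynomials
tends to $0$. These products and the constants span all polynomials, so
$\bE\tr P(W^*A^NW,B^N)\to\tau(P(a,b))$ for every $P$.

Changing one $W_j$ changes $P(W^*A^NW,B^N)$ by a matrix of bounded norm and rank
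$O(k)$. By the bounded differences inequality \cite{McD}, the trace deviates from
its mean by more than $t$ with probability $O(\exp(-ct^2N/k^2))$. Hence traces
converge almost surely.

\emph{Norms.} Fix selfadjoint polynomials $P_1,P_2$ with coefficients in $M_n$,
and fix $y>\lmax(P_1(a)+P_2(b))$. Let $\omega_1,\omega_2,g$ be given by Corollary
\ref{cor:sum}. For large $N$, the matrices
\[
C_1=(\omega_1-P_1(A^N))^{-1},\qquad C_2=(\omega_2-P_2(B^N))^{-1}
\]
are positive and uniformly bounded, by strong convergence. By balance and
incoherence,
\begin{equation}\label{eq:small}
\max_j\bigl\|\overline{(C_1)}_j-g\bigr\|\to0,\qquad\|C_2-g\|_{(\log^7N)}\to0 .
\end{equation}
Fix $\theta>0$ and a constant $L$, and put $q=\lceil L\log N\rceil$. Apply Lemma
\ref{lem:split} with $r=2q$ and $\mathcal C=\{C_1\}$. Now
$s=O(k^2r^3)=O(\log^6N)$.

Let $F\in\cH_{2q}$, and write $F_{(0)}=(1-\Pi)F$ and $F_{(1)}=\Pi F$. Use
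(\ref{eq:var}) with $C=W^*C_1W$ and $w=g^{-1}F_{(0)}$, and then with $C=C_2$ and
$w=g^{-1}F_{(1)}$. For large $N$, Lemma \ref{lem:split} and (\ref{eq:small}) give
\begin{align*}
\ip{F}{(\omega_1-W^*P_1(A^N)W)F}
&\ge\ip{F_{(0)}}{g^{-1}F_{(0)}}-2\theta\|g^{-1}\|^2\|F_{(0)}\|^2,\\
\ip{F}{(\omega_2-P_2(B^N))F}
&\ge\ip{F_{(1)}}{g^{-1}F_{(1)}}-2\theta\|g^{-1}\|^2\|F_{(1)}\|^2 .
\end{align*}
Add these inequalities, using that $\Pi$ commutes with $g$ and that
$\omega_1+\omega_2-g^{-1}=y$. For $X=W^*P_1(A^N)W+P_2(B^N)$ we obtain
\[
\ip{F}{XF}\le\bigl(y+2\theta\|g^{-1}\|^2\bigr)\|F\|^2,\qquad F\in\cH_{2q}.
\]
Choose a constant $K$ with $\|X\|\le K$ for all $N$. Lemma \ref{lem:moment},
applied to $X+K$ with $\Lambda=y+2\theta\|g^{-1}\|^2+K$, gives
\[
\bP\bigl(\lmax(X)>y+2\theta\|g^{-1}\|^2+\theta\bigr)
\le nN\Bigl(\frac\Lambda{\Lambda+\theta}\Bigr)^{2q}.
\]
For large $L$ this is summable in $N$. Let $\theta\to0$, and then let $y$
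decrease to $\lmax(P_1(a)+P_2(b))$. By the Borel--Cantelli lemma,
(\ref{eq:lin}) holds almost surely for $(W^*A^NW,B^N)$. It holds simultaneously
for all $P_1,P_2$ with rational coefficients, and so for all $P_1,P_2$. Lemma
\ref{lem:lin} gives the upper bound for all norms. The lower bound follows from
the convergence of traces.
\end{proof}

\begin{corollary}\label{cor:perm}
Let $A^N$ and $B^N$ be deterministic tuples converging strongly to $a$ and $b$,
with $B^N$ incoherent. Let $V$ be a uniformly random $N\times N$ signed
permutation matrix. Then, almost surely, $(V^*A^NV,B^N)$ converges strongly to
$(a,b)$ in the reduced free product.
\end{corollary}

\begin{proof}
Choose partitions whose blocks have size between $\log^{3/2}N$ and
$3\log^{3/2}N$. The matrix $V$ has the law of $\Sigma W$, where $\Sigma$ is a
uniform permutation matrix independent of $W$. Fix a monomial $P$ and $t>0$. By
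Hoeffding's inequality for sampling without replacement \cite{Hoe}, the
probability that some block average of the diagonal of $\Sigma^*P(A^N)\Sigma$
differs from $\tr P(A^N)$ by more than $t$ is $O(N\exp(-ct^2\log^{3/2}N))$. This
is summable, so $\Sigma^*A^N\Sigma$ is almost surely balanced. Apply Theorem
\ref{thm:main} conditionally on the matrices $\Sigma$.
\end{proof}

\section{Fast transforms and the limits of the edges}

In this section $H$ is an $N\times N$ unitary matrix with $|H_{ij}|=N^{-1/2}$,
such as the Fourier or the Walsh--Hadamard matrix. The letter $D$ denotes a
diagonal matrix of independent uniform signs, and $W$ now denotes a uniformly
random signed permutation matrix of full size. Different subscripts indicate
independent copies.

\begin{lemma}\label{lem:flat}
Let $B^N$ be deterministic and converge strongly. Almost surely:

$1^o$ the conjugate of $B^N$ by $HD$, or by $H^*D$, is balanced for the partition
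into singletons;

$2^o$ the conjugate of $B^N$ by $HD_1HD_2$ is incoherent;

$3^o$ the conjugate of $B^N$ by $HW$ is incoherent.
\end{lemma}

\begin{proof}
Let $C$ be deterministic with $\|C\|\le1$. The entry $(HDCDH^*)_{il}$ is a
quadratic form in the signs. Its matrix $(H_{ik}C_{kk'}\overline H_{lk'})_{k,k'}$
has Hilbert--Schmidt norm at most $N^{-1/2}$. By the Hanson--Wright inequality
\cite{RV}, outside an event of probability $O(N^2\exp(-cN^{1/6}))$,
\begin{equation}\label{eq:HW}
\Bigl|(HDCDH^*)_{il}-\sum_kH_{ik}\overline H_{lk}\,C_{kk}\Bigr|\le N^{-1/3}
\quad\text{for all }i,l .
\end{equation}
For $i=l$ the sum equals $\tr C$. Taking for $C$ the normalized monomials in
$B^N$ proves $1^o$, since $H^*$ satisfies the same assumptions as $H$.

In general, the sum in (\ref{eq:HW}) differs from $\delta_{il}\tr C$ by at most
$\max_k|C_{kk}-\tr C|$. After one conjugation this maximum is at most $N^{-1/3}$.
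After a second one, all entries therefore differ from $\delta_{il}\tr C$ by at
most $2N^{-1/3}$. The difference has $\|\cdot\|_{(s)}$-norm at most $2sN^{-1/3}$,
which proves $2^o$.

For $3^o$, write $W=D\Sigma$ and apply (\ref{eq:HW}) to $\Sigma C\Sigma^*$. The
sum becomes $\sum_kH_{ik}\overline H_{lk}C_{\sigma(k)\sigma(k)}$ for a uniform
permutation $\sigma$. It has mean $\delta_{il}\tr C$, and a transposition changes
it by at most $4/N$. By the bounded differences inequality for permutations
\cite{McD}, it is within $N^{-1/3}$ of its mean, except with probability
$O(\exp(-cN^{1/3}))$. We conclude as before.
\end{proof}

\begin{theorem}\label{thm:fast}
Let $A_0^N,\dots,A_\ell^N$ be deterministic tuples, each converging strongly. Let
$U_1,\dots,U_\ell$ be independent, each distributed as
\[
D_0HD_1HD_2HD_3\qquad\text{or as}\qquad W_1HW_2 .
\]
Then, almost surely,
$(A_0^N,\,U_1A_1^NU_1^*,\dots,U_\ell A_\ell^NU_\ell^*)$ converges strongly to the
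reduced free product of the limits.
\end{theorem}

\begin{proof}
By induction and conditioning, it suffices to treat one pair $(A^N,UB^NU^*)$. For
$U=D_0HD_1HD_2HD_3$, this pair is unitarily equivalent to $(D_1A'D_1,B')$, where
\[
A'=(H^*D_0)A^N(H^*D_0)^*,\qquad B'=(HD_2HD_3)B^N(HD_2HD_3)^* .
\]
By Lemma \ref{lem:flat}, almost surely $A'$ is balanced for singletons and $B'$ is
incoherent. Apply Theorem \ref{thm:main} conditionally on $D_0,D_2,D_3$.

For $U=W_1HW_2$, the pair is unitarily equivalent to
$(W_1^*A^NW_1,\,HW_2B^NW_2^*H^*)$. Apply Lemma \ref{lem:flat}, and then Corollary
\ref{cor:perm} conditionally on $W_2$.
\end{proof}

For $p,\gamma\in(0,1)$, let $\mathrm{Sp}(p,\gamma)$ be the interval
$[\lambda_-(p,\gamma),\lambda_+(p,\gamma)]$, with $0$ added if $p>\gamma$ and with
$1$ added if $p+\gamma>1$. This is the spectrum of the compression of a projection
of trace $\gamma$ to the range of a free projection of trace $p$ (see
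\cite{Col}).

\begin{corollary}\label{cor:conj}
Let $S\subseteq\{1,\dots,N\}$ satisfy $|S|/N\to p$. Almost surely, the spectrum of
each of the following matrices converges to $\mathrm{Sp}(p,\gamma)$ in Hausdorff
distance.

$1^o$ The matrix $P_S$, where $S$ is uniformly random of the given size, and $P$
is a projection with $\max_j|P_{jj}-\gamma|\to0$ and
$\max_{i\ne j}|P_{ij}|\le(\log N)^{-8}$.

$2^o$ The matrix $H'H'^*$, where $H'$ is the submatrix of $H$ with rows $S$ and
columns $S'$. Here $S$ and $S'$ are independent and uniformly random of the given
sizes, and $|S'|/N\to\gamma$.

$3^o$ The matrix $(UPU^*)_S$, where $S$ is deterministic, $P$ is any
deterministic projection with $\tr P\to\gamma$, and $U=HD_1HD_2HD_3$.
\end{corollary}

\begin{proof}
Let $Q$ be a deterministic coordinate projection of rank $|S|$. A projection
whose trace has a limit in $(0,1)$ converges strongly. In $1^o$, the matrix $P$ is
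incoherent, since polynomials in $P$ are affine. So Corollary \ref{cor:perm}
applies to $Q$ and $P$. In $2^o$, apply Theorem \ref{thm:fast} with $U=W_1HW_2$ to
two coordinate projections. In $3^o$, take for $Q$ the projection onto the
coordinates in $S$, and apply Theorem \ref{thm:fast}. The factor $D_0$ can be
omitted, because it commutes with $Q$.

In each case we have two projections $Q',P'$ which converge strongly to a free
pair. The assertion follows from the convergence of the spectrum of
$Q'P'Q'+2(1-Q')$.
\end{proof}

Statement $1^o$ covers every sequence of equiangular tight frames with limiting
aspect ratio in $(0,1)$, as well as the other tight frames of coherence
$O(N^{-1/2})$. It is the convergence of the edges conjectured in \cite{HZG}. For
$p=\gamma=\delta\le1/2$, statement $2^o$ gives $\|H'\|\to2\sqrt{\delta(1-\delta)}$
almost surely, and in expectation by bounded convergence. This is the limit
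conjectured in \cite{Tro}. By conditioning on the sizes, both statements also hold
for independent sampling.

\section{Examples}

\begin{example}
Let $C$ be a symmetric conference matrix of order $N$, for instance a Paley
matrix. Then $P=\frac12(1+C/\sqrt{N-1})$ is a projection with diagonal $1/2$. For
a uniformly random set $S$ with $|S|/N\to p<1/2$, Corollary \ref{cor:conj} shows
that the extreme eigenvalues of $C_S/\sqrt N$ converge to $\pm2\sqrt{p(1-p)}$.
\end{example}

\begin{example}\label{ex:comb}
The condition $\epsilon\log N\to0$ of Section 4 cannot be weakened to
$\epsilon\log N=O(1)$. The obstruction is the familiar Dirac comb. Fix
$\alpha+\beta<1$, and choose $c>0$ with $c\log(1/(\alpha\beta))<1$. Let
$k=\lfloor c\log m\rfloor$, and let $U$ be the direct sum of $m$ Fourier matrices
of order $k^2$. Then $N=mk^2$ and $\epsilon=1/k$, so $\epsilon\log N\to1/c$.

In each summand, the rows and columns indexed by multiples of $k$ form a
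$k\times k$ matrix with all entries equal to $1/k$, which has norm $1$. It is kept
with probability $(\alpha\beta)^k$, and $m(\alpha\beta)^k\to\infty$. Hence
$\|U'\|=1$ with probability tending to $1$, although $\lambda_+(\alpha,\beta)<1$.
Taking $\alpha=\beta=p<1/2$ and
$P=\frac12\left(\begin{smallmatrix}1&U\\U^*&1\end{smallmatrix}\right)$ gives the
same conclusion for Theorem \ref{thm:frames}.
\end{example}

\begin{example}\label{ex:two}
Theorem \ref{thm:fast} fails for $U=D_0HD_1HD_2$, even for traces. Let $H=H^*$ be
the Walsh--Hadamard matrix on $\mathbb F_2^m$. Let $A=B$ be the diagonal matrix of
the character $x\mapsto(-1)^{v\cdot x}$, where $v\ne0$. Then $HAH$ is the
translation $T_v$, and the pair $(A,UBU^*)$ is unitarily equivalent to
$(T_v,D_1T_vD_1)$. Now $D_1T_vD_1=D'T_v$, where $D'(x)=D_1(x)D_1(x+v)$ is invariant
under translation by $v$. So $A$ and $UBU^*$ are commuting symmetries of trace
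zero, for every choice of the signs. Their commutator $A(UBU^*)A(UBU^*)$ has trace
$1$, whereas freeness would give $0$.
\end{example}

\end{document}
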